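\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{quest}{Question}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Int}{int}

\title{Link maps of 2-spheres in $S^4$ with one singular component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a link map of any number of 2-spheres in $S^4$ is link homotopically trivial as soon as all but one of its components are embedded.
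This was conjectured by Bartels and Teichner in 1999.
The embedded components are allowed to be wild.
The proof rests on a criterion for pulling one sphere away from an arbitrary link map, in terms of its self-intersection number and the augmentation ideal of the free Milnor group.
We establish the criterion by building disjoint 3-manifolds in $S^4\times[0,1]$ and surgering each along curves which bound disks away from the others.
\end{abstract}

\maketitle

\section*{Introduction}

Link homotopy was introduced by Milnor \cite{Mil54} in 1954 as a way to study linking while ignoring knotting.
For 2-spheres in $S^4$ it behaves very differently than it does for circles in $S^3$.
In 1959, Andrews and Curtis \cite{AC59} found an embedded sphere which is essential in the complement of a 2-knot, but their link comes apart once the knot is allowed to cross itself.
The first pair of spheres which cannot be pulled apart was found by Fenn and Rolfsen \cite{FR86} in 1986, and both of its components have double points.
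In 1999, Bartels and Teichner \cite{BT99} answered a question of Massey and Rolfsen \cite{MR85} by proving that every smoothly embedded link of 2-spheres is link homotopically trivial.
In the introduction to that paper, they conjectured that this remains true when one of the components is only mapped into the complement of the others.
Schneiderman and Teichner \cite{ST19} proved the two-component case in 2019, using Freedman's disk embedding theorem.

Our goal is to prove the conjecture for any number of components.
A \textit{link map} is a finite collection of continuous maps $S^2\to S^4$ with pairwise disjoint images, and a \textit{link homotopy} is a homotopy through link maps.
A link map is \textit{trivial} if it is link homotopic to a collection of constant maps, or equivalently to the unlink.

\begin{customthm}{\ref{thm: main}}
Let $f=(f_0,f_1,\dots,f_m)$ be a link map of 2-spheres in $S^4$.
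If $f_1,\dots,f_m$ are injective, then $f$ is trivial.
\end{customthm}

No smoothness or local flatness is assumed.
Thus every nontrivial link map has at least two non-embedded components, and the Fenn--Rolfsen example shows that two is the right number.
To our knowledge, for three or more components the theorem is new even when every component is a topological embedding.

We deduce the theorem from a criterion in which nothing is assumed to be embedded.
If $f_1,\dots,f_m$ are generic immersions with complement $X$, then $\pi_1(X)$ maps onto the free Milnor group $Q$ of rank $m$.
Let $R=\Z[Q]$, let $I\subset R$ be the augmentation ideal, and let $\lambda$ be the $R$-valued intersection form of $X$.

\begin{customthm}{\ref{thm: criterion}}
For each $m\geq 1$ there is an integer $j=j(m)$ with the following property.
Let $(f_0,f_1,\dots,f_m)$ be a link map in which $f_1,\dots,f_m$ are generic immersions with complement $X$, and suppose that:
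\begin{enumerate}
    \item $\lambda(f_0,f_0)=0$ in $R$, and
    \item $[f_0]=0$ in $H_2(X;R/I^j)$.
\end{enumerate}
Then $(f_0,f_1,\dots,f_m)$ is link homotopic to $(*,f_1,\dots,f_m)$, where $*$ is a constant map.
\end{customthm}

The argument takes place in $S^4\times[0,1]$, and its plan comes from Bohm's work on periodic 2-knots \cite{Boh25}.
Bohm needs to slice a 2-knot while controlling how the slice ball meets a second codimension two submanifold.
Following Kervaire \cite{Ker65} and Sunukjian \cite{Sun15}, the knot is first spanned by a 3-manifold, which is then surgered to a ball.
The point we borrow is to compute the fundamental group of the joint complement and to use only curves which die there, which Bohm calls \textit{viable}.
In \cite{Boh25} the surgeries must also respect a spin structure, and this leaves an Arf invariant as an obstruction.
Our 3-manifolds may cross themselves, so there is no framing condition, and all of the difficulty lies in making the curves viable.

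We begin with the products $f_i\times[0,1]$ for $i\geq 1$, and deliberately add $S^2\times S^1$ summands to them.
Each summand surrounds a 2-sphere $c$, and forces a meridian $x_i$ to act trivially on $c$ in the complement.
Condition (2) lets us write $f_0$ as a sum of terms $r(x_i-1)c$ with $r\in I^m$, and condition (1) lets us position the spheres $c$ so that their mutual linking does not spoil this equation.
Then $f_0$ bounds a singular 3-ball in the complement.
The ball links each new $S^1$ factor, but only by an element of $I^m$, which the relevant Milnor group cannot see.
The $S^1$ factors are therefore viable.
Surgering them removes the summands and leaves a singular concordance, which a theorem of \cite{BT99} converts to a link homotopy.
Finally, when $f_1,\dots,f_m$ are embeddings, both conditions follow from Alexander duality.

Bartels \cite{Bar01} showed that smooth links of $n$-spheres in $S^{n+2}$ bound disjoint singular balls for all $n\geq2$, and by work of Borodzik, Powell and Teichner \cite{BPT25} they are link homotopically trivial.
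Our proof uses the Hurewicz theorem for $\pi_2$ and general position for 2-spheres in dimension five, and it leaves the following open.

\begin{quest}
Does Theorem \ref{thm: main} hold for link maps of $n$-spheres in $S^{n+2}$ when $n\geq3$?
\end{quest}

Several other ideas in this paper have earlier sources.
The strategy of building a singular concordance first, and the use of finger moves to make fundamental groups nilpotent, are those of \cite{BT99}.
For $m=1$ the element $\lambda(f_0,f_0)$ is one of Kirk's invariants \cite{Kir88}, and its extensions to more components were studied by Stirling \cite{Sti23} and by Audoux, Meilhan and Yasuhara \cite{AMY23}.
Kirk observed that his invariants vanish if a component is smoothly embedded.
Schneiderman and Teichner extended this to wild embeddings and proved that the invariants classify two-component link maps \cite{ST19}.
Powers of the augmentation ideal of $\Z[\Z]$ already play a role in their proof, and the linking spheres in Section \ref{sec: criterion} are their Whitney spheres.
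We do not use their classification or the disk embedding theorem.

Also related is the recent preprint \cite{Pro26}, which announces that every smooth link of 2-spheres is slice.
Slicing the embedded components does not by itself make $f_0$ null-homotopic in the complement of the slice balls, and our argument is independent of that work.

\subsection*{Outline}
Section \ref{sec: prelim} collects background on link maps, Milnor groups and finger moves.
In Section \ref{sec: algebra}, we show that a class with zero self-intersection which is divisible by a high power of $I$ has a decomposition of a special form.
In Section \ref{sec: concordance}, we turn such a decomposition into a link concordance.
We prove Theorem \ref{thm: criterion} in Section \ref{sec: criterion} and Theorem \ref{thm: main} in Section \ref{sec: main}, where we also treat a singular component of higher genus.

\section{Preliminaries on link maps and Milnor groups}\label{sec: prelim}

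\subsection{Link homotopy and link concordance}

\begin{defn}
A \textit{link concordance} from a link map $(f_i)$ to a link map $(f_i')$ is a collection of continuous maps $S^2\times[0,1]\to S^4\times[0,1]$ with pairwise disjoint images, which restrict to the $f_i$ in $S^4\times\{0\}$ and to the $f_i'$ in $S^4\times\{1\}$.
\end{defn}

\begin{thm}[{Bartels--Teichner \cite[Theorem 5]{BT99}; see also \cite{BPT25}}]\label{thm: BT}
Link concordant link maps of 2-spheres in $S^4$ are link homotopic.
\end{thm}

We call a smooth map \textit{generic} if it is in general position.
Any link map can be made generic by an arbitrarily small link homotopy, after which its components are immersions with transverse double points.

\begin{lem}\label{lem: add point}
If $(f_1,\dots,f_m)$ is generic and trivial, then so is any link map $(*,f_1,\dots,f_m)$ with $*$ constant.
\end{lem}
\begin{proof}
Take the link homotopy to be smooth.
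Its track has dimension three in $S^4\times[0,1]$, so a generic level-preserving path starting at $*$ misses it.
\end{proof}

\subsection{Milnor groups}

Let $V$ be either $S^4$ or $S^4\times[0,1]$, and let $n=\dim V$.

\begin{defn}
A \textit{system} in $V$ is a finite collection of generic proper maps $Y_i\to V$ with pairwise disjoint images, where each $Y_i$ is a compact connected $(n-2)$-manifold.
We call the $Y_i$ its \textit{members}, and use the same symbols for their images.
\end{defn}

Removing a member from a system changes the fundamental group of the complement by killing the meridians of that member.
In particular, this group is normally generated by meridians.
The singular points have codimension at least two in $Y_i$, so any two meridians of $Y_i$ are conjugate up to inversion.

\begin{defn}
A \textit{Milnor relator} is a commutator of two based meridians of the same member.
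The \textit{Milnor group} of a system is the quotient of the fundamental group of its complement by all Milnor relators.
\end{defn}

The Milnor group of a system with $k$ members is generated by $k$ abelian normal subgroups.
By Fitting's theorem, it is nilpotent of class at most $k$.
We write $G=G_1\supset G_2\supset\cdots$ for the lower central series of a group $G$.

The \textit{free Milnor group} $Q$ is the group generated by $x_1,\dots,x_m$ subject to the relations that each $x_i$ commutes with its conjugates.
It is nilpotent of class at most $m$, and it is torsion-free \cite{Mil54,Dar19}.
The next fact is well known (compare \cite{Sti23,AMY23}), and we include the short proof.

\begin{lem}\label{lem: milnor group}
Let $X$ be the complement of a generic link map $(f_1,\dots,f_m)$, and choose a based meridian of each $f_i$.
Sending $x_i$ to the $i$th meridian defines an isomorphism from $Q$ to the Milnor group.
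\end{lem}
\begin{proof}
The meridians generate $H_1(X)\cong\Z^m$, so they generate the nilpotent Milnor group, and the map is onto.
It now suffices to find a homomorphism $\pi_1(X)\to Q$ taking the chosen meridians to the $x_i$, since it will factor through the Milnor group.

Suppose that we have such a homomorphism to $Q/Q_k$.
As $H_1(X)$ is free, the obstruction to lifting it to $Q/Q_{k+1}$ lies in $\Hom(H_2(X),Q_k/Q_{k+1})$.
By Alexander duality, $H_2(X)$ is generated by the Clifford tori around the double points.
On such a torus the obstruction is the commutator of two conjugates of some $x_i^{\pm1}$, which is trivial.
So a lift exists, and we correct its values on the meridians by a homomorphism $H_1(X)\to Q_k/Q_{k+1}$.
The induction ends at $Q/Q_{m+1}=Q$.
\end{proof}

\subsection{Finger moves}\label{subsec: finger}

Consider a system with complement $X$, and an embedded arc in the interior of $V$ which joins a member to itself and otherwise misses the system.
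A \textit{finger move} pushes one sheet along the arc and through the other sheet, inside a small ball $B$ around the arc.
It creates two double points if $n=4$, and a circle of double points if $n=5$.
Let $X'$ be the new complement, and put $X^\circ=X\setminus B=X'\setminus B$.
We use three standard properties; see \cite[\S1.5]{FQ90} and \cite{BT99}.
\begin{enumerate}
    \item[(F1)] Up to homotopy, $X$ is obtained from $X^\circ$ by attaching an $(n-1)$-cell along the linking sphere of the arc. In particular, $\pi_1(X^\circ)\cong\pi_1(X)$.
    \item[(F2)] The meridians at the two ends, joined along the arc, commute in $X'$. Indeed, they become the two circles of a Clifford torus around a new double point.
    \item[(F3)] If $n=4$, then $\pi_1(X')$ is exactly the quotient of $\pi_1(X^\circ)$ by this commutator.
\end{enumerate}
Every Milnor relator arises from an arc in this way, up to conjugacy.
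By general position, finitely many such arcs can be chosen disjoint from each other, from any further generic maps of codimension two, and from any finite set of curves.

\subsection{Intersection numbers}

For the rest of the paper, $R=\Z[Q]$ and $I$ is its augmentation ideal.
We write $r\mapsto\bar r$ for the involution which inverts group elements, and $A^*$ for the conjugate transpose of a matrix $A$ over $R$.

Let $X$ be as in Lemma \ref{lem: milnor group}.
The left $R$-module $H_2(X;R)$ is the second homology of the $Q$-cover of $X$.
It carries the hermitian intersection form $\lambda$, with $\lambda(rc,sd)=r\lambda(c,d)\bar s$.
A sphere in $X$ with a whisker determines a class in this module, and the conditions in Theorem \ref{thm: criterion} do not depend on the whisker.

The augmentation of $\lambda(c,c)$ is an intersection number in $S^4$, so it is zero.
Since $Q$ has no elements of order two, it follows that $\lambda(c,c)=r+\bar r$ for some $r\in R$.
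Hence $\lambda$ is \textit{even}, by which we mean that the Gram matrix of every finite family of classes has the form $\ell+\ell^*$.

\section{Powers of the augmentation ideal}\label{sec: algebra}

This section is algebraic.
All of the constants in it depend only on $Q$, and this uniformity is what will let us handle wild embeddings.

\subsection{Background}

We need the following classical facts.
For the first, see \cite{NG67} and \cite[Ch.~10 and \S11.2]{Pas77}; the second is due to Jennings \cite{Jen55}.

\begin{thm}\label{thm: AR}
Let $N$ be a finitely generated nilpotent group, with augmentation ideal $I_N\subset\Z[N]$.
\begin{enumerate}
    \item The ring $\Z[N]$ is Noetherian, and $I_N$ has the Artin--Rees property: for each submodule $M'$ of a finitely generated module $M$ and each $k$, there is a $j$ such that $M'\cap I_N^jM\subset I_N^kM'$.
    \item If $N$ is torsion-free, then $\bigcap_j I_N^j=0$.
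\end{enumerate}
\end{thm}

\begin{lem}\label{lem: tor}
Let $M$ be a finitely generated left $R$-module and let $q\geq1$.
For each $k$ there is a $j\geq k$ such that $\Tor_q^R(R/I^j,M)\to\Tor_q^R(R/I^k,M)$ is zero.
\end{lem}
\begin{proof}
Since $R$ is Noetherian, dimension shifting reduces us to $q=1$.
Write $M=F/M'$ with $F$ finitely generated and free.
Then $\Tor_1^R(R/I^j,M)=(M'\cap I^jF)/I^jM'$, and the Artin--Rees property applies.
\end{proof}

\begin{lem}\label{lem: divisible}
For each $k$ there is a $j$ such that, for every connected complex $X$ with $\pi_1(X)=Q$, any class in $\pi_2(X)$ which vanishes in $H_2(X;R/I^j)$ lies in $I^k\pi_2(X)$.
\end{lem}
\begin{proof}
The Hopf exact sequence
\[ \Tor_3^R(R/I^j,\Z)\longrightarrow \pi_2(X)/I^j\pi_2(X)\longrightarrow H_2(X;R/I^j) \]
is natural in $j$.
Choose $j$ by applying Lemma \ref{lem: tor} with $M=\Z$ and $q=3$.
\end{proof}

\subsection{Skew elements}

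Since $Q$ has no elements of order two, every $y\in R$ with $\bar y=-y$ has the form $z-\bar z$.
We need to know that $z$ can be taken in a high power of $I$ when $y$ lies in a much higher one.

\begin{lem}\label{lem: skew}
For each $k\geq1$ there is a $j$ such that every $y\in I^j$ with $\bar y=-y$ equals $z-\bar z$ for some $z\in I^k$.
\end{lem}
\begin{proof}
For an abelian group $M$ with involution, let $\hat H(M)$ be the group of fixed elements modulo those of the form $u+\bar u$.
We first show that the finite groups $\hat H(I/I^j)$ have trivial inverse limit.

Consider the finite quotient rings of $R$ in which $2$ and $I$ are nilpotent.
The rings $R/(I^j+2^tR)$ are cofinal among these.
So are the rings $(\Z/2^t)[P]$, where $P$ runs over the finite 2-group quotients of $Q$.
Writing $\Z_2$ for the 2-adic integers, we get
\[ \varprojlim_j\,(R/I^j)\otimes\Z_2\cong\varprojlim_P\,\Z_2[P]. \]
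Inverse limits of compact abelian groups are exact, so they commute with $\hat H$.
Tensoring a finitely generated abelian group with $\Z_2$ does not change $\hat H$.
Therefore $\varprojlim\hat H(R/I^j)\cong\varprojlim\hat H(\Z_2[P])$.

Now $\hat H(\Z_2[P])$ is the $\F_2$-vector space with basis $\{p\in P\mid p^2=1\}$.
The pro-2 completion of a finitely generated torsion-free nilpotent group is torsion-free.
By compactness, each $P$ is therefore covered by some $P'$ whose involutions all map to $1\in P$.
So the limit is $\F_2$, generated by $1$.
Since $R/I^j=\Z\oplus I/I^j$, we conclude that $\varprojlim\hat H(I/I^j)=0$.

As these groups are finite, there is a $j\geq k$ for which $\hat H(I/I^j)\to\hat H(I/I^k)$ is zero.
Given $y\in I^j$ with $\bar y=-y$, write $y=z_0-\bar z_0$, and subtract an integer so that $z_0\in I$.
Then $z_0$ is fixed modulo $I^j$, so $z_0\equiv u+\bar u$ modulo $I^k$ for some $u$.
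Take $z=z_0-u-\bar u$.
\end{proof}

\subsection{Balanced decompositions}

Let $w=(w_1,\dots,w_s)$ be the row vector which lists all of the products
\[ (x_{i_1}-1)(x_{i_2}-1)\cdots(x_{i_{m+1}}-1). \]
Its entries generate $J:=I^{m+1}$ as a right ideal.
Splitting off the last factor, we write
\begin{equation}\label{eq: w}
    w_a=r_a(x_{i(a)}-1),\qquad r_a\in I^m.
\end{equation}

\begin{defn}\label{def: balanced}
Let $M$ be a left $R$-module with an even hermitian form $\lambda$.
A \textit{balanced decomposition} of $g\in M$ consists of classes $c_1,\dots,c_s\in M$ and a matrix $\ell\in\Mat_s(R)$ such that:
\[ g=\sum_a w_ac_a,\qquad \ell+\ell^*=\big(\lambda(c_a,c_b)\big),\qquad w\ell=0. \]
\end{defn}

In the next section, $\ell$ will become a matrix of linking numbers in dimension five.
The three equations force $\lambda(g,g)=w(\ell+\ell^*)w^*=0$.
For sufficiently divisible classes, this is the only restriction.

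\begin{prop}\label{prop: balanced}
There is an integer $k$, depending only on $m$, such that for every $(M,\lambda)$ as above, each $g\in I^kM$ with $\lambda(g,g)=0$ has a balanced decomposition.
\end{prop}
\begin{proof}
We first choose $k$.
For $e\geq m+1$, the kernel of multiplication $I^e\otimes_RJ\to J$ is $\Tor_1^R(R/I^e,J)$.
By Lemma \ref{lem: tor}, we may fix $e$ so that this kernel maps to zero in $J\otimes_RJ$.
It follows that
\begin{equation}\label{eq: kernel dies}
    \ker\big(I^e\otimes_RI^e\to R\big)\ \text{ maps to zero in }\ J\otimes_RJ.
\end{equation}
By Lemma \ref{lem: skew}, we may then fix $k\geq e$ so that each skew element of $I^{k}$ is $z-\bar z$ for some $z\in I^{2e}$.

Both $I^e\otimes_RI^e$ and $J\otimes_RJ$ carry the involution $\tau(u\otimes v)=\bar v\otimes\bar u$.
Define
\[ \Phi\colon\Mat_s(R)\to J\otimes_RJ,\qquad \Phi(A)=\sum_{a,b}w_aA_{ab}\otimes\bar w_b, \]
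so that $\Phi(A^*)=\tau\Phi(A)$.
This is the tensor product of two surjections onto $J$, namely $u\mapsto wu$ on column vectors and $u\mapsto uw^*$ on row vectors.
By right exactness, $\Phi$ is onto and
\begin{equation}\label{eq: ker Phi}
    \ker\Phi=\{A_1+A_2^*\mid wA_1=wA_2=0\}.
\end{equation}

Now write $g=\sum_pv_pd_p$ with $v_p\in I^k$ and $d_p\in M$, and write the Gram matrix of the $d_p$ as $\ell_0+\ell_0^*$.
Choose a matrix $t$ such that the row vector $v=(v_p)$ equals $wt$, and put $c_a=\sum_pt_{ap}d_p$.
Then $g=\sum_aw_ac_a$, and the Gram matrix of the $c_a$ is $A+A^*$, where $A=t\ell_0t^*$.
The element $\Phi(A)$ is the image of
\[ \xi=\sum_{p,q}v_p(\ell_0)_{pq}\otimes\bar v_q\in I^e\otimes_RI^e. \]

Multiplication takes $\xi$ to $y=v\ell_0v^*\in I^{k}$, and $y+\bar y=\lambda(g,g)=0$.
Thus $y=z-\bar z$ with $z\in I^{2e}$.
Choose $\zeta\in I^e\otimes_RI^e$ whose product is $z$.
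Then $\xi-\zeta+\tau\zeta$ has product zero, so it vanishes in $J\otimes_RJ$ by \eqref{eq: kernel dies}.
Choose a matrix $B$ such that $\Phi(B)$ is the image of $\zeta$.
By \eqref{eq: ker Phi},
\[ A-B+B^*=A_1+A_2^*\qquad\text{with}\qquad wA_1=wA_2=0. \]
The matrix $\ell=A_1+A_2$ satisfies $w\ell=0$ and $\ell+\ell^*=A+A^*$.
\end{proof}

\section{Constructing link concordances}\label{sec: concordance}

Throughout this section, $V=S^4\times[0,1]$.

\subsection{Surgery on viable curves}

We adapt the following term from \cite{Boh25}.

\begin{defn}
Let $Y_0,\dots,Y_m$ be a system in $V$.
A closed curve in the interior of $Y_i$ is \textit{viable} if it is trivial in the Milnor group of the system formed by the other $m$ members.
\end{defn}

\begin{lem}\label{lem: viable surgery}
Suppose that each $Y_i'$ is obtained from the abstract manifold $Y_i$ by surgery on a framed link of viable curves.
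Then there are maps $Y_i'\to V$ with pairwise disjoint images which agree with the original maps on $\partial Y_i'=\partial Y_i$.
\end{lem}
\begin{proof}
Let $X_i$ be the complement of the members other than $Y_i$.
In $\pi_1(X_i)$, each surgery curve of $Y_i$ is a product of finitely many Milnor relators.
Choose an arc for every relator that occurs, for all $i$ at once.
We take the arcs to be disjoint from each other and from the surgery curves, with interiors missing the whole system.
Do the finger moves along these arcs.
The members remain disjoint, and by (F1) and (F2), each surgery curve of $Y_i$ now bounds a singular disk in the interior of $V$ which misses the other members.
Since $2+2<5$, we may assume that disks belonging to different members are disjoint.

We now have maps with disjoint images on the complexes formed by attaching 2-cells to the $Y_i$ along their surgery curves.
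The trace of the surgery on $Y_i$ retracts to the $i$th complex.
Restricting the retraction to $Y_i'$ gives the required map.
\end{proof}

\subsection{Spheres with prescribed linking}

For the rest of the section, we fix the following setup:
\begin{itemize}
    \item $(f_1,\dots,f_m)$ is a generic link map whose complement $X$ has $\pi_1(X)=Q$, with $x_i$ a based meridian of $f_i$,
    \item $g\colon S^2\to X$ is a map with a whisker, and
    \item $(c_a,\ell)$ is a balanced decomposition of $[g]\in\pi_2(X)=H_2(X;R)$.
\end{itemize}
We identify $X$ with $X\times\{0\}\subset V$.

\begin{lem}\label{lem: spheres}
There are disjointly embedded copies $S_a\times D^3$ of $S^2\times D^3$ in $X\times(0,1)$, for $1\leq a\leq s$, with the following property.
Let $W$ be the complement of their interiors in $X\times[0,1]$, and let $S_a'=S_a\times\{d_0\}$ for a point $d_0\in\partial D^3$.
Then $\pi_1(W)=Q$, and for suitable whiskers,
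\[ [g]=\sum_aw_a[S_a']\quad\text{in }\pi_2(W). \]
\end{lem}
\begin{proof}
Represent the $c_a$ by a generic family of immersed spheres in $X$ with whiskers.
Their normal Euler numbers are even, so after adding kinks we may assume that their normal bundles are trivial.

At each double point of the family, declare one of the two sheets to be the upper one.
Let $\ell'_{ab}\in R$ be the sum of the contributions to $\lambda(c_a,c_b)$ of the double points at which $c_a$ is upper and $c_b$ is lower, with the upper sheet taken first.
Then $\ell'+\ell'^*$ is the Gram matrix of the $c_a$, so $\ell-\ell'$ is skew-hermitian.
Since $Q$ has no elements of order two, $\ell-\ell'$ is a sum of matrices $\pm(hE_{ab}-h^{-1}E_{ba})$, where $h\in Q$ and the $E_{ab}$ are matrix units.
Pushing a finger of $c_a$ through $c_b$ along a suitable arc creates two double points with contributions $h$ and $-h$.
Making opposite choices of upper sheet at these two points changes $\ell'$ by $\pm(hE_{ab}-h^{-1}E_{ba})$, with either sign available.
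This also applies when $a=b$.
We may therefore arrange that $\ell'=\ell$.

Place the spheres in $X\times\{\frac12\}$ and raise the upper sheet slightly near each double point.
This gives disjointly embedded spheres $S_a$.
Frame them using the normal framings in $X$ and the vertical direction, and let $d_0$ point along a normal vector in $X$.

The spheres have codimension three, so $\pi_1(W)=Q$.
Since $W$ contains $X\times\{0\}$, the exact sequence of the pair $(X\times[0,1],W)$ splits, and gives
\[ \pi_2(W)=H_2(W;R)=\pi_2(X)\oplus\bigoplus_bR\,\mu_b, \]
where $\mu_b$ is the meridian 2-sphere of $S_b$.
Project $S_a'$ vertically down to $X\times\{0\}$.
The coefficient of $\mu_b$ in $[S_a']$ is the equivariant intersection number of the track of this projection with $S_b$.
The track meets $S_b$ once for each double point at which $c_a$ is upper and $c_b$ is lower.
Thus, with the $\mu_b$ suitably oriented,
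\[ [S_a']=c_a+\sum_b\ell_{ab}\,\mu_b. \]
Multiplying by $w_a$ and summing gives the result, because $w\ell=0$.
\end{proof}

\subsection{Adding and removing summands}

\begin{prop}\label{prop: concordance}
In the setup above, $(g,f_1,\dots,f_m)$ is link concordant to $(*,f_1,\dots,f_m)$.
\end{prop}
\begin{proof}
We build a system $Y_0,\dots,Y_m$ in $V$, and then surger it.

\medskip
\noindent\textbf{The members $Y_1,\dots,Y_m$.}
Fix a flat disk $D^2\subset\Int D^3$ with boundary circle $C$.
We call $S_a\times C\cong S^2\times S^1$ the $a$th \textit{ring}.
With $i(a)$ as in \eqref{eq: w}, join this ring to $f_{i(a)}\times[0,1]$ by the following arc.
It leaves $S_a\times D^3$ along a segment in one $D^3$ fiber, ending next to the base point of $S_a'$.
It then runs back along the whisker of $S_a'$, and finally runs out along the tail of the meridian $x_{i(a)}$.
By general position, we may take these arcs to be disjointly embedded in the interior of $V$, and to lie in $W$ apart from their initial segments and endpoints.

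Let $Y_i$ be the connected sum of $f_i\times[0,1]$ with all of the rings having $i(a)=i$, formed using thin tubes along the arcs.
As an abstract manifold, $Y_i$ is a connected sum of $S^2\times[0,1]$ with copies of $S^2\times S^1$.
For a point $p_a\in S_a$ away from the tube, put
\[ \gamma_a=\{p_a\}\times C\subset Y_{i(a)},\qquad \Delta_a=\{p_a\}\times D^2. \]
Surgery on the curves $\gamma_a$, with their product framings, turns each $Y_i$ back into $S^2\times[0,1]$.

\medskip
\noindent\textbf{The member $Y_0$.}
Let $U=V\setminus(Y_1\cup\dots\cup Y_m)$.
Let $W^-\subset U$ be obtained from $W$ by deleting neighborhoods of the arcs which contain the tubes.
Arcs have codimension four, so $W^-\to W$ is an isomorphism on $\pi_1$ and $\pi_2$.

Take a meridian loop of $C$ in $D^3$, based at $d_0$, whose tail runs alongside the initial segment of the $a$th arc.
Its product with $S_a$ is a map $S^2\times S^1\to U$, so this meridian of the ring acts trivially on $[S_a']\in\pi_2(U)$.
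Sliding the meridian along the tube shows that it equals $x_{i(a)}^{\pm1}$ in $\pi_1(U)$.
Hence $(x_{i(a)}-1)[S_a']$ vanishes in $\pi_2(U)$, and there is an element
\[ e_a\in\pi_3(U,W^-)\qquad\text{with}\qquad\partial e_a=(x_{i(a)}-1)[S_a']\in\pi_2(W^-). \]
The group $\pi_3(U,W^-)$ is a module over $\Z[\pi_1(W^-)]=R$.
By \eqref{eq: w} and Lemma \ref{lem: spheres}, the element
\begin{equation}\label{eq: e}
    e=\sum_br_be_b
\end{equation}
has boundary $[g]$.
After making $g$ generic, we may represent $e$ by a generic proper map of a 3-ball $Y_0\to U$ with boundary $g$.
Now $Y_0,\dots,Y_m$ is a system.

\medskip
\noindent\textbf{The curves $\gamma_a$ are viable.}
Fix $a$ and put $i=i(a)$.
Let $G$ be the Milnor group of the system with $Y_i$ removed.
That system has $m$ members, so $G_{m+1}=1$.
Let $A\subset G$ be the normal closure of a meridian $y$ of $Y_0$.
It is abelian, and we write it additively.
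Let $\Pi$ be the fundamental group of the complement of all members other than $Y_0$ and $Y_i$.
Then $G/A$ is a quotient of $\Pi$, so conjugation makes $A$ a $\Z[\Pi]$-module.
If $I_\Pi$ denotes the augmentation ideal, then
\begin{equation}\label{eq: nilpotent}
    I_\Pi^mA\subset G_{m+1}=1.
\end{equation}

The disk $\Delta_a$ misses all members other than $Y_0$ and $Y_i$.
It is also disjoint from $W^-$, and its boundary is disjoint from $U$.
Counting intersections with $\Delta_a$, with signs and group elements, therefore defines a homomorphism
\[ \pi_3(U,W^-)\to\Z[\Pi],\qquad e'\mapsto e'\cdot\Delta_a. \]
It is linear with respect to the ring map $R\to\Z[\Pi]$ induced by the inclusion of $W^-$.
Every $r_b$ lies in $I^m$, so \eqref{eq: e} shows that $e\cdot\Delta_a\in I_\Pi^m$.

Make $\Delta_a$ transverse to $Y_0$ and puncture it at the intersection points.
This expresses $\gamma_a$ as a product of meridians of $Y_0$, one for each point.
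The meridian at such a point is $y^{\pm1}$, conjugated by the loop which reaches the point through $\Delta_a$ and returns along $Y_0$.
Only the class of that loop in $\Pi$ matters, since $A$ is abelian.
Thus in $A$ we have
\[ \gamma_a=\pm\,\overline{(e\cdot\Delta_a)}\;y\in I_\Pi^mA. \]
By \eqref{eq: nilpotent}, $\gamma_a$ is viable.

\medskip
\noindent\textbf{Surgery.}
Apply Lemma \ref{lem: viable surgery} to the curves $\gamma_a$.
We obtain a link concordance from $(f_1,\dots,f_m)$ to itself, together with a singular 3-ball bounded by $g$ in its complement.
Make these maps generic, and join the center of the ball to $S^4\times\{1\}$ by a path which misses the other components.
The ball and the path together give a map of $S^2\times[0,1]$ running from $g$ to a constant map.
\end{proof}

\section{Pulling one component away}\label{sec: criterion}

We can now combine the previous two sections.
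The only remaining issue is that the finger moves needed to arrange $\pi_1(X)=Q$ may pierce a null-homology of $f_0$.

\begin{thm}\label{thm: criterion}
For each $m\geq 1$ there is an integer $j=j(m)$ with the following property.
Let $(f_0,f_1,\dots,f_m)$ be a link map in which $f_1,\dots,f_m$ are generic immersions with complement $X$, and suppose that:
\begin{enumerate}
    \item $\lambda(f_0,f_0)=0$ in $R$, and
    \item $[f_0]=0$ in $H_2(X;R/I^j)$.
\end{enumerate}
Then $(f_0,f_1,\dots,f_m)$ is link homotopic to $(*,f_1,\dots,f_m)$, where $*$ is a constant map.
\end{thm}
\begin{proof}
Take $k$ from Proposition \ref{prop: balanced}, and then take $j$ from Lemma \ref{lem: divisible}.
We may assume that $f_0$ is generic.

The group $\pi_1(X)$ is finitely generated and $Q$ is finitely presented.
By Lemma \ref{lem: milnor group}, the kernel of $\pi_1(X)\to Q$ is therefore normally generated by finitely many Milnor relators.
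Choose disjoint arcs for these which miss $f_0$, and let $X^\circ$ be the complement in $X$ of small balls around the arcs.
By (F1), the kernel of $H_2(X^\circ;R/I^j)\to H_2(X;R/I^j)$ is generated as an $R$-module by the linking spheres of the arcs.
So by tubing $f_0$ to copies of the linking spheres along suitable paths, we obtain a map $g$ into $X^\circ$ whose class in $H_2(X^\circ;R/I^j)$ is zero.
The linking spheres are null-homotopic in $X$.
Hence $g$ is homotopic to $f_0$ in $X$, and $\lambda(g,g)=0$.
Now do the finger moves, obtaining $(f_1',\dots,f_m')$ with complement $X'\supset X^\circ$.
By (F3) we have $\pi_1(X')=Q$, and $g$ satisfies both hypotheses in $X'$.

By Lemma \ref{lem: divisible}, the class $[g]$ lies in $I^k\pi_2(X')$.
By Proposition \ref{prop: balanced}, it has a balanced decomposition.
Proposition \ref{prop: concordance} and Theorem \ref{thm: BT} then give a link homotopy from $(g,f_1',\dots,f_m')$ to $(*,f_1',\dots,f_m')$.
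Finally, move $*$ into $X^\circ$ and undo the finger moves.
\end{proof}

\section{Link maps with one singular component}\label{sec: main}

The goal of this section is the following theorem.

\begin{thm}\label{thm: main}
Let $f=(f_0,f_1,\dots,f_m)$ be a link map of 2-spheres in $S^4$.
If $f_1,\dots,f_m$ are injective, then $f$ is trivial.
\end{thm}

A wild embedding must be approximated by a generic immersion before Theorem \ref{thm: criterion} applies, and we have no control over the double points that this creates.
We therefore verify the two hypotheses inside a compact set which is chosen before the approximation.

\begin{prop}\label{prop: open set}
Let $f=(f_0,f_1,\dots,f_m)$ be a link map with $m\geq1$.
Suppose that the image of $f_0$ lies in a connected open set $E\subset S^4$ which misses the other components, that $H_2(E)=0$, and that $H_1(E)$ is finitely generated and free.
Then $f$ is link homotopic to $(*,f_1',\dots,f_m')$ for some generic link map $(f_1',\dots,f_m')$ which is link homotopic to $(f_1,\dots,f_m)$.
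\end{prop}
\begin{proof}
Let $\pi=\pi_1(E)$ and $N=\pi/\pi_{m+1}$.
Stallings' theorem \cite{Sta65} states that a homomorphism which is bijective on $H_1$ and surjective on $H_2$ induces isomorphisms on all lower central quotients.
Since $H_2(\pi)=0$, it applies to a map from a free group to $\pi$.
Thus $N$ is a finitely generated free nilpotent group, and in particular it is torsion-free.

By the universal coefficient theorem, $H_2(E;M)=0$ for every abelian group $M$ with trivial action.
Each module $\Z[N]/I_N^q$ has a finite filtration whose quotients have trivial action, so
\begin{equation}\label{eq: vanishing}
    H_2(E;\Z[N]/I_N^q)=0\qquad\text{for all }q.
\end{equation}
Let $\lambda_N$ be the $\Z[N]$-valued intersection form of $E$.
The reduction of $\lambda_N(f_0,f_0)$ modulo $I_N^q$ depends only on the class of $f_0$ in the group \eqref{eq: vanishing}.
Hence $\lambda_N(f_0,f_0)$ lies in every power of $I_N$, and it is zero by Theorem \ref{thm: AR}(2).

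Let $j=j(m)$.
Homology has compact supports, so there is a compact connected codimension zero submanifold $E_0\subset E$ with $f_0$ in its interior such that $\pi_1(E_0)\to N$ is onto and $[f_0]=0$ in $H_2(E_0;\Z[N]/I_N^j)$.
The kernel of $\pi_1(E_0)\to N$ is normally generated by finitely many elements, each of which maps into $\pi_{m+1}$.
So there is a compact connected submanifold $E_1$ with $E_0\subset E_1\subset E$ such that this kernel maps into $\pi_1(E_1)_{m+1}$.

Now make $f_1,\dots,f_m$ generic by a link homotopy which is small enough to miss $E_1$.
Call the result $(f_1',\dots,f_m')$, and let $X\supset E_1$ be its complement.
Since $Q_{m+1}=1$, the composite
\[ \pi_1(E_0)\to\pi_1(E_1)\to\pi_1(X)\to Q \]
factors through a homomorphism $N\to Q$.
The induced ring map takes $\lambda_N(f_0,f_0)$ to $\lambda(f_0,f_0)$, and it takes $I_N^j$ into $I^j$.
Both hypotheses of Theorem \ref{thm: criterion} therefore hold for $(f_0,f_1',\dots,f_m')$.
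\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We use induction on $m$.
The case $m=0$ holds because $\pi_2(S^4)=0$.

For $m\geq1$, the union $Z$ of the images of $f_1,\dots,f_m$ is homeomorphic to a disjoint union of $m$ spheres.
Put $E=S^4\setminus Z$.
Alexander duality, which holds for all compact subsets in \v{C}ech cohomology, gives
\[ \tilde H_0(E)\cong\check H^3(Z)=0,\qquad H_1(E)\cong\check H^2(Z)\cong\Z^m,\qquad H_2(E)\cong\check H^1(Z)=0. \]
By Proposition \ref{prop: open set}, $f$ is link homotopic to $(*,f_1',\dots,f_m')$, where $(f_1',\dots,f_m')$ is generic and link homotopic to $(f_1,\dots,f_m)$.
The latter is trivial by induction, so $f$ is trivial by Lemma \ref{lem: add point}.
\end{proof}

The same argument allows the singular component to have positive genus, provided that its loops are invisible to the Milnor group.

\begin{cor}
Let $(f_1,\dots,f_m)$ be a smooth link of 2-spheres with complement $X$.
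Let $F$ be a closed connected oriented surface, and let $f_0\colon F\to X$ be a map such that $\pi_1(F)\to\pi_1(X)\to Q$ is trivial.
Then $(f_0,f_1,\dots,f_m)$ is homotopic, through maps with disjoint images, to a collection of constant maps.
\end{cor}
\begin{proof}
The map $f_0$ lifts to the $Q$-cover, so it defines a class in $H_2(X;R)$.
Since $H_2(X)=0$ and $H_1(X)$ is free, we have $H_2(X;R/I^q)=0$ for all $q$, as in \eqref{eq: vanishing}.
Together with Theorem \ref{thm: AR}(2), this shows that the class satisfies both hypotheses of Theorem \ref{thm: criterion}.

The tubing and finger moves in the proof of that theorem apply to $F$ without change.
They produce a link map $(f_1',\dots,f_m')$ whose complement $X'$ has $\pi_1(X')=Q$, and a map $g\colon F\to X'$ which satisfies both hypotheses and is trivial on $\pi_1$.
Such a map is homotopic to the composite of a degree one map $F\to S^2$ with a sphere representing the same class in $H_2(X';R)$.
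Theorem \ref{thm: criterion} lets us shrink this sphere to a point.
Since $(f_1',\dots,f_m')$ is link homotopic to $(f_1,\dots,f_m)$, Theorem \ref{thm: main} and Lemma \ref{lem: add point} finish the proof.
\end{proof}

\begin{thebibliography}{AMY23}

\bibitem[AC59]{AC59}
J.~J. Andrews and M.~L. Curtis, \textit{Knotted 2-spheres in the 4-sphere}, Ann. of Math. \textbf{70} (1959), 565--571.

\bibitem[AMY23]{AMY23}
B.~Audoux, J.-B. Meilhan and A.~Yasuhara, \textit{Higher order Kirk invariants of link maps}, arXiv:2311.03015.

\bibitem[Bar01]{Bar01}
A.~Bartels, \textit{Higher dimensional links are singular slice}, Math. Ann. \textbf{320} (2001), 547--576.

\bibitem[Boh25]{Boh25}
R.~Bohm, \textit{Equivariant concordance of periodic 2-knots in $S^4$}, arXiv:2508.16778.

\bibitem[BPT25]{BPT25}
M.~Borodzik, M.~Powell and P.~Teichner, \textit{Link concordance implies link homotopy}, arXiv:2503.04348.

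\bibitem[BT99]{BT99}
A.~Bartels and P.~Teichner, \textit{All two dimensional links are null homotopic}, Geom. Topol. \textbf{3} (1999), 235--252.

\bibitem[Dar19]{Dar19}
J.~Darn\'e, \textit{Milnor invariants of braids and welded braids up to homotopy}, arXiv:1904.10677.

\bibitem[FQ90]{FQ90}
M.~H. Freedman and F.~Quinn, \textit{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[FR86]{FR86}
R.~Fenn and D.~Rolfsen, \textit{Spheres may link homotopically in 4-space}, J. London Math. Soc. \textbf{34} (1986), 177--184.

\bibitem[Jen55]{Jen55}
S.~A. Jennings, \textit{The group ring of a class of infinite nilpotent groups}, Canad. J. Math. \textbf{7} (1955), 169--187.

\bibitem[Ker65]{Ker65}
M.~Kervaire, \textit{Les n\oe uds de dimensions sup\'erieures}, Bull. Soc. Math. France \textbf{93} (1965), 225--271.

\bibitem[Kir88]{Kir88}
P.~Kirk, \textit{Link maps in the four sphere}, Differential Topology (Siegen, 1987), Lecture Notes in Math. 1350, Springer, 1988.

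\bibitem[Mil54]{Mil54}
J.~Milnor, \textit{Link groups}, Ann. of Math. \textbf{59} (1954), 177--195.

\bibitem[MR85]{MR85}
W.~S. Massey and D.~Rolfsen, \textit{Homotopy classification of higher-dimensional links}, Indiana Univ. Math. J. \textbf{34} (1985), 375--391.

\bibitem[NG67]{NG67}
Y.~Nouaz\'e and P.~Gabriel, \textit{Id\'eaux premiers de l'alg\`ebre enveloppante d'une alg\`ebre de Lie nilpotente}, J. Algebra \textbf{6} (1967), 77--99.

\bibitem[Pas77]{Pas77}
D.~S. Passman, \textit{The algebraic structure of group rings}, Wiley, 1977.

\bibitem[Pro26]{Pro26}
\textit{Pronilpotent completions of groups and concordance theory}, preprint, arXiv:2612.34007.

\bibitem[ST19]{ST19}
R.~Schneiderman and P.~Teichner, \textit{The group of disjoint 2-spheres in 4-space}, Ann. of Math. \textbf{190} (2019), 669--750.

\bibitem[Sta65]{Sta65}
J.~Stallings, \textit{Homology and central series of groups}, J. Algebra \textbf{2} (1965), 170--181.

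\bibitem[Sti23]{Sti23}
S.~Stirling, \textit{Three-component link homotopy}, arXiv:2307.08836.

\bibitem[Sun15]{Sun15}
N.~Sunukjian, \textit{Surfaces in 4-manifolds: concordance, isotopy, and surgery}, Int. Math. Res. Not. (2015), 7950--7978.

\end{thebibliography}

\end{document}
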